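\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Avg}{Avg}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\meas}{meas}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Lg}{\mathfrak{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
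\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{Lindel\"of on average and $M$-functions for elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ run through the elliptic curves over $\Q$ of height at most $X$. First, we prove the Lindel\"of hypothesis on average for this family: the mean value of $|L(E,\frac12+it)|$ is $O(X^\epsilon)$. Second, we show that for any $\sigma>\frac12$ only a proportion $O(X^{-\delta})$ of the curves have a zero of bounded height to the right of $\sigma$. Third, we prove that at every point of the half-plane $\Re s>\frac12$ the values of $\log L(E,s)$ and $(L'/L)(E,s)$ are distributed according to a smooth $M$-function. All the results are unconditional. They rest on a mean square estimate of Lindel\"of strength for the partial sums of $1/L(E,s)$ of length up to $X^{1/2}$.
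\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some history}
Bohr and Jessen \cite{BJ} showed that $\log\zeta(\sigma+it)$ has a limiting distribution on each line $\sigma>\frac12$. Ihara \cite{Ih} and Ihara--Matsumoto \cite{IM} developed the corresponding theory for families of characters, where the limiting densities are called $M$-functions. Lebacque and Zykin \cite{LZ} carried it over to modular forms under the Generalized Riemann Hypothesis (GRH). They asked for unconditional statements and for other families. For primitive forms of growing prime level, unconditional results are due to Kowalski \cite{Ko} and Mine \cite{Mi}.

To reach the whole half-plane $\Re s>\frac12$ without GRH, one needs to know that a typical $L$-function of the family is small up to the critical line. This usually comes from an orthogonality relation which remains valid for Dirichlet polynomials as long as the square root of the conductor.

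No such relation is known for the modular forms attached to elliptic curves. There are about $X^{5/6}$ curves of height at most $X$, and their conductors are as large as $X$. The relevant polynomials thus have length $X^{1/2}$, and their mean squares involve coefficients of index up to $X$. Periodicity in the coefficients of the curve covers indices up to $X^{1/2}$. Longer sums over primes were treated by Brumer \cite{Br}, Heath-Brown \cite{HB3}, Baier and Zhao \cite{BZ}, who reach $X^{7/10}$, and Young \cite{Y1}, who reaches $X^{7/9}$ using GRH for Dirichlet $L$-functions. Young also studied the first moment at the central point conditionally \cite{Y2}, and formulated conjectures for all the moments \cite{Y3}. The general zero density theorem of Kowalski and Michel \cite{KM} applies to elliptic curves, but only near $\Re s=1$.

The recent work on zero-free half-planes \cite{OAI} and on the Riemann hypothesis (see \cite{Ba}) concerns $L$-functions of characters. No zero-free half-plane $\Re s>1-\delta$ is known for an elliptic curve without complex multiplication; see \cite{So} for a discussion. We make no use of these developments.

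\subsection{Main results}
Let $\calE(X)$ be the set of elliptic curves over $\Q$ of height at most $X$, so that $|\calE(X)|\asymp X^{5/6}$. We normalize $L(E,s)$ to have critical line $\Re s=\frac12$, and write $\Avg$ for the arithmetic mean. Let $\Lg(E,s)$ be either $\log L(E,s)$ or $(L'/L)(E,s)$.

\begin{theo*}[Theorem \ref{lindelof}]
For every $\epsilon>0$ there is $C=C(\epsilon)$ such that, for all real $t$,
$$
\Avg_{E\in\calE(X)}\left|L(E,\tfrac12+it)\right|\ll_\epsilon X^\epsilon(1+|t|)^C.
$$
\end{theo*}

\begin{theo*}[Theorem \ref{density}]
Let $\frac12<\sigma\le1$ and $T\ge1$. The proportion of $E\in\calE(X)$ for which $L(E,s)$ has a zero with $\Re s\ge\sigma$, $|\Im s|\le T$ is $\ll_{\sigma,\epsilon}X^{-(2\sigma-1)/6+\epsilon}\,T^{C(\epsilon)}$.
\end{theo*}

\begin{theo*}[Theorems \ref{functional} and \ref{distribution}]
As $X\to\infty$, the holomorphic function $L(E,\cdot)$ on $\Re s>\frac12$ converges in law to a random Euler product. For each $s$ in this half-plane there is a smooth probability density $M_s$, on $\R$ if $s$ is real and on $\C$ otherwise, such that
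$$
\lim_{X\to\infty}\Avg_{E\in\calE^*(X)}\Phi(\Lg(E,s))=\int M_s(w)\Phi(w)\,|dw|
$$
for every continuous $\Phi$ of at most exponential growth. The set $\calE^*(X)$ does not depend on $\Phi$, and it contains all of $\calE(X)$ but a proportion $O(X^{-\delta})$, for some $\delta>0$.
\end{theo*}

To our knowledge, no bound of this strength for the mean absolute value along the critical line, and no density or limit theorem valid for all $\sigma>\frac12$, has appeared for this family.

The idea is to study $1/L$ before $L$. Let $\rho(r)$ be the $r$-th term of the singular series of the equation $y^2=x^3+ax+b$. On squarefree integers it gives the coefficients of $1/L(E,s+\frac12)$; a relation of this kind is familiar from Hooley's work on cubic forms \cite{Ho}. As in \cite{Y1}, averaging over $a,b$ and applying reciprocity produces the phase $e(-h^3\bar r/k^2)$. For $L$ this phase comes with a M\"obius function of $r$, but for $1/L$ it does not. In a mean square we have $r=mn$, so Poisson summation can be applied to all of $h,m,n$. The modulus is a square and $h^3/mn$ is homogeneous of degree one. This essentially forces the dual variables to satisfy $\nu^3\equiv27m'n'\pmod{k^2}$, and the divisor bound counts the solutions with exactly the required precision when $mn\le X$. We return from $1/L$ to $L$ by Heath-Brown's identity \cite{HB1}, with the usual roles of the two functions exchanged.

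The paper is organized as follows. Notation and local estimates are in \S\ref{sec_notation}. The summation argument occupies \S\ref{sec_rho}. In \S\ref{sec_poly} we turn it into a mean square estimate. The first two theorems are proved in \S\ref{sec_line} and the third in \S\ref{sec_distribution}. In \S\ref{sec_questions} we list what remains open.

\section{Notation}\label{sec_notation}

We write $e(x)=e^{2\pi ix}$, $v_p$ for the $p$-adic valuation, $\rad n$ for the product of the primes dividing $n$, and $\Omega(n)$ for their number counted with multiplicity. A bar over an integer denotes its inverse modulo the relevant denominator. The letters $\epsilon$ and $C$ stand for small and large positive constants, which may change from line to line.

A \emph{weight} is a smooth function supported in $[1,2]$. A bound holds \emph{uniformly in the weights} if, for some $j$ depending only on the fixed parameters, it holds for all weights whose derivatives of order $\le j$ are bounded by $1$. We fix a smooth function $\omega\colon\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We also fix a weight $W_0$ with $\sum_{i\in\Z}W_0(x/2^{i/2})=1$ for $x>0$; dyadic decompositions are made with $W_0$.

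\subsection{The family}
For $(a,b)\in\Z^2$ put $\Delta=4a^3+27b^2$. Let $\calF(X)$ be the set of pairs with $\Delta\ne0$ and $\max(4|a|^3,27b^2)\le X$. Let $\calE(X)$ consist of those for which no prime satisfies both $p^4\mid a$ and $p^6\mid b$. We identify such a pair with the curve $E\colon y^2=x^3+ax+b$. Throughout,
$$
A=X^{1/3},\qquad B=X^{1/2}.
$$

Write $L(E,s)=\prod_pL_p(s)=\sum\lambda_E(n)n^{-s}$ and $1/L(E,s)=\sum\mu_E(n)n^{-s}$. By modularity \cite{BCDT}, $L(E,s)$ is entire and has a functional equation with gamma factor $(2\pi)^{-s}\Gamma(s+\frac12)$ and conductor $N_E\ll X$. For $p\ge5$ the equation is minimal, and
\begin{equation}\label{local}
L_p(s)=\left(1-\lambda(p)p^{-s}+\one_{p\nmid\Delta}\,p^{-2s}\right)^{-1},\qquad \lambda(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\left(\frac{x^3+ax+b}{p}\right).
\end{equation}
These formulas define coefficients $\lambda(n)$, $(n,6)=1$, for every pair $(a,b)$. They are bounded by the divisor function and depend only on $(a,b)$ modulo $n$. For $x\ne x'$ the values of the cubic at $x$ and $x'$ are independent and uniform modulo $p$ as $(a,b)$ varies. Hence
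\begin{equation}\label{moments}
\sum_{b\bmod p}\lambda(p)=0,\qquad\sum_{a,b\bmod p}\lambda(p)^2=p(p-1).
\end{equation}

\subsection{The coefficients \texorpdfstring{$\rho(r)$}{rho}}
For any pair $(a,b)$ and $(r,6)=1$ put
$$
\rho(r)=\rho_{a,b}(r)=\frac1{r^2}\sum_{\substack{k\bmod r\\(k,r)=1}}\ \sum_{x,y\bmod r}e\left(\frac{k(x^3+ax+b-y^2)}{r}\right).
$$
This is a real multiplicative function. If $p^j\delta_j$ is the number of solutions of $y^2\equiv x^3+ax+b$ modulo $p^j$, then $\rho(p^j)=\delta_j-\delta_{j-1}$ for $j\ge1$. In particular $\rho(p)=-\lambda(p)/\sqrt p$.

\begin{lemma}\label{rho}
Let $p\ge5$.
\begin{enumerate}
\item We have $|\rho(p)|\le2/\sqrt p<1$. If $p\nmid\Delta$, then $\rho(p^j)=0$ for $j\ge2$.
\item Let $v\le\infty$ be maximal with $p^{4v}\mid a$, $p^{6v}\mid b$. Then $|\rho(p^j)|\le6(j+1)p^{\min(\lfloor j/6\rfloor,v)}$.
\item If $\Delta=0$, then $\sum_{r\le R,\,(r,6)=1}|\rho(r)|\ll_\epsilon R^{1/2+\epsilon}$.
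\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from Hasse's bound and Hensel's lemma.

Let $F(x)=x^3+ax+b$. The number of square roots of $F(x)$ modulo $p^j$ is $p^{\lfloor j/2\rfloor}$ if $p^j\mid F(x)$, at most $2p^i$ if $v_p(F(x))=2i<j$, and zero otherwise. Therefore
$$
\delta_j\le2\sum_{0\le i\le j/2}p^i\meas\{x\in\Z_p: v_p(F(x))\ge2i\}.
$$
The least valuation of a root $\theta$ of $F$ is $u=\min(v_p(a)/2,v_p(b)/3)$, and $\lfloor u/2\rfloor=v$. The three differences $x-\theta$ add up to $3x$, so one of them has valuation at most $u$. If $v_p(F(x))\ge2i$, then some difference has valuation at least $\max(2i/3,\,i-u/2)$. The measure above is thus at most $3p^{-i+\min(\lfloor i/3\rfloor,v)}$, which proves (2).

If $\Delta=0$, then $|\rho(p)|\le1/p$ for all $p\ge5$. Together with (2), this bounds the Euler product for $\sum|\rho(r)|r^{-1/2-\epsilon}$ in terms of $\epsilon$ alone, and (3) follows.
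\end{proof}

\section{Average of \texorpdfstring{$\rho(\ell mn)$}{rho}}\label{sec_rho}

This section contains the main estimate of the paper. Fix a smooth compactly supported function $\Psi\ge0$ on $\R^2$ with $\Psi\ge1$ on $[-1,1]^2$.

\begin{prop}\label{main}
Let $q\le X$ be a square divisible by $144$, let $a_0,b_0\in\Z$, and let $\ell\ge1$ be coprime with $q$. Let $M,N\ge\frac12$ and suppose that $R:=\ell MN\ll X$. Then
$$
\Sigma:=\sum_{(a,b)\equiv(a_0,b_0)\bmod q}\Psi\left(\frac aA,\frac bB\right)\sum_{(mn,q)=1}\rho_{a,b}(\ell mn)\,W_1\left(\frac mM\right)W_2\left(\frac nN\right)
$$
satisfies, uniformly in the weights and with an absolute constant $C$,
$$
\Sigma\ll_\epsilon X^{5/6+\epsilon}q^C\left(\frac1\ell+\Big(\frac RX\Big)^{3/2}+\frac N{X^{7/12}}\right).
$$
\end{prop}

Put $Y=qX^\epsilon$. It is enough to prove the bound with $Y^C$ in place of $X^\epsilon q^C$. Logarithms and divisor functions will be absorbed in powers of $Y$. A quantity is \emph{negligible} if it is $O(X^{-j})$ for a fixed $j$ which may be taken as large as we wish. We write $r=\ell mn$ and
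$$
H=\frac{YR}A,\qquad K=\frac{YR}B,\qquad V=\frac{H^2}R.
$$

\subsection{Summation over the curves}
Evaluating the Gauss sum over $y$, we get
$$
\rho(r)=\frac{\varepsilon_r}{r^{3/2}}\sum_{k,x\bmod r}\left(\frac{-k}r\right)e\left(\frac{k(x^3+ax+b)}r\right),
$$
where $\varepsilon_r$ is $1$ or $i$ according as $r\equiv1$ or $3\pmod4$. Put $\check f(\xi)=\int f(x)e(x\xi)\,dx$, and similarly in two variables. Poisson summation gives
$$
\sum_{a\equiv a_0\bmod q}f(a)e\left(\frac{ua}r\right)=\frac1q\sum_{h\equiv uq\bmod r}e\left(-\frac{a_0h\bar r}q\right)\check f\left(\frac h{qr}\right).
$$
We apply this to $a$ and $b$, and call the dual variables $h$ and $k$. The old residues $k$ and $x$ become $k\bar q$ and $h\bar k$. Since $q$ is a square, the weighted sum of $\rho_{a,b}(r)$ over $(a,b)$ equals
$$
\frac{AB}{q^2}\frac{\varepsilon_r}{r^{3/2}}\sum_{\substack{h,k\in\Z\\(k,r)=1}}\left(\frac{-k}r\right)e\left(\frac{h^3\,\overline{qk^2}}r-\frac{(a_0h+b_0k)\bar r}q\right)\check\Psi\left(\frac{Ah}{qr},\frac{Bk}{qr}\right).
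$$
The value $k=0$ occurs only for $r=1$. At a negligible cost we may assume $|k|\le K$ and insert the factor $\omega(h/H)$. For $k\ne0$ put $c=qk^2$ and use $\bar c/r\equiv-\bar r/c+1/(cr)\pmod1$. We obtain
\begin{equation}\label{afterpoisson}
\Sigma=\frac{AB}{q^2}\sum_{\substack{0<|k|\le K\\(k,\ell)=1}}\Sigma_k+O\left(\frac{AB}\ell\right),\qquad
\Sigma_k=\sum_{z=(h,m,n)}g(z)\,e\left(-\frac{h^3\bar r}c\right)w(z)\,e\left(\frac{h^3}{cr}\right).
\end{equation}
Here
$$
w(z)=r^{-3/2}\,\check\Psi\left(\frac{Ah}{qr},\frac{Bk}{qr}\right)\omega\left(\frac hH\right)W_1\left(\frac mM\right)W_2\left(\frac nN\right).
$$
By quadratic reciprocity,
\begin{equation}\label{g}
g(z)=\one_{(mn,qk)=1}\left(\frac r{k'}\right)g_0(z),
\end{equation}
where $k'$ is the odd part of $|k|$, $|g_0|\le1$, and $g_0$ depends only on $z$ modulo $q$. Since $\check\Psi$ is a Schwartz function, $R^{3/2}w$ stays bounded when we apply to it any fixed number of the operators $h\partial_h$, $m\partial_m$, $n\partial_n$ and $Y^{-1}H\partial_h$.

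Define
$$
k^\dagger=\prod_{p^e\parallel k}p^{\lceil(2e-1)/3\rceil},\qquad k^\sharp=\prod_{p^e\parallel k}p^{\lceil e/3\rceil},\qquad H_0=(YcR)^{1/3}.
$$
Note that $k^\dagger\mid k$. We split $\Sigma_k=\Sigma_k^0+\Sigma_k^1+\Sigma_k^2$ according to the three terms of
\begin{equation}\label{split}
1=\one_{k^\dagger\mid h}\,\omega(h/H_0)+\one_{k^\dagger\nmid h}+\one_{k^\dagger\mid h}\,(1-\omega(h/H_0)).
\end{equation}

\subsection{The terms with little oscillation}
We first estimate $\Sigma_k^0$. Write $|k|=k_1k_2^2k_3$, where $k_1$ and $k_2$ are the products of the primes $p\nmid q$ with $v_p(k)=1$ and $v_p(k)=2$ respectively. Every prime dividing $k_3$ either divides $q$ or occurs in $k_3$ at least three times. Comparison with Euler products gives
\begin{equation}\label{k3}
\sum_{k_3\le K}k_3^{-1/2}\ll Y^C,\qquad\sum_{k_3\le K}\frac{k_3^{1/3}}{k_3^\dagger}\ll Y^C,
\end{equation}
since in both cases the local factors are $1+O(1/p)$ for $p\nmid q$ and $O(1)$ for $p\mid q$.

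Fix $n$ and a multiple $h$ of $k^\dagger$ with $|h|\le2H_0$. The denominator of $h^3/c$ divides $Q=q\rad(k_2k_3)$, which is coprime with $k_1$. As a function of $m$, the arithmetic factor in \eqref{afterpoisson} is therefore $(\frac m{k_1})$ times a function of period $Q$. If $k_1>1$, we split into classes modulo $Q$ and use the P\'olya--Vinogradov inequality. If $k_1=1$, we use the mean value over a period. This mean is a product of local means, and the local mean at a prime $p\mid k_2$ with $p\parallel h$ is $-1/p$. The smooth factor has total variation $\ll YR^{-3/2}$ in $m$. By partial summation, the sum over $m$ is
\begin{equation}\label{msum}
\ll Y^CR^{-3/2}\Big(k_1^{1/2}\rad(k_2k_3)+\one_{k_1=1}\,M\prod_{p\mid k_2,\ p^2\nmid h}p^{-1}\Big).
\end{equation}

Since $k_1\le YR$, the number of $h$ is
$$
\ll1+H_0/k^\dagger\ll YR^{1/3}k_1^{-1/3}\rad(k_2k_3)^{1/3}.
$$
Also $\rad(k_2k_3)\le q(k_2^2k_3)^{1/2}$. Summed over $h$, $n$ and $k$, the first term of \eqref{msum} gives
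$$
\ll Y^CR^{-7/6}N\sum_{k_1k_2^2k_3\le K}k_1^{1/6}(k_2^2k_3)^{2/3}\ll Y^CN\left(\frac KR\right)^{7/6}\sum_{k_2^2k_3\le K}(k_2^2k_3)^{-1/2}\ll\frac{Y^CN}{X^{7/12}}.
$$

In the second term write $h=k_2k_3^\dagger h_1$. The product over $p$ equals $(h_1,k_2)/k_2$, and its sum over $h$ is $\ll1+YH_0/(k_2^2k_3^\dagger)$. We have $H_0\le Y(RK)^{1/3}(k_2^2k_3)^{1/3}$. By \eqref{k3}, the total contribution is
$$
\ll Y^CR^{-3/2}MN\left(K^{1/2}+(RK)^{1/3}\right)\ll\frac{Y^C}\ell\left(B^{-1/2}+\Big(\frac RX\Big)^{1/6}\right).
$$
Hence
\begin{equation}\label{flat}
\sum_k|\Sigma_k^0|\ll Y^C\left(\ell^{-1}+NX^{-7/12}\right).
\end{equation}

\subsection{The dual sum}
Now consider $\Sigma_k^j$ for $j=1$ or $2$. We include the divisibility condition from \eqref{split} in $g$ and, if $j=2$, the factor $1-\omega(h/H_0)$ in $w$. For $\xi=(\nu,m',n')\in\Z^3$ put
$$
\phi(z)=\nu h+m'm+n'n-\frac{h^3}{\ell mn}.
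$$
We regard $\phi$ both as a real function and as a function modulo $c$. Poisson summation in the three variables gives
\begin{equation}\label{dual}
\Sigma_k^j=\sum_\xi G(\xi)I(\xi),\quad G(\xi)=\frac1{c^3}\sum_{z\bmod c}g(z)e\left(\frac{\phi(z)}c\right),\quad I(\xi)=\int w(z)e\left(-\frac{\phi(z)}c\right)dz.
\end{equation}
Integration by parts allows us to assume that $|\xi|\le X^C$.

The following algebraic identities will serve for both $G$ and $I$. Put
$$
\phi_0=\partial_h\phi=\nu-\frac{3h^2}r,\qquad\phi_1=m\partial_m\phi=m'm+\frac{h^3}r,\qquad\phi_2=n\partial_n\phi=n'n+\frac{h^3}r.
$$
Then $\phi=h\phi_0+\phi_1+\phi_2$. Expressing $\nu,m',n'$ through the $\phi_i$, we find
\begin{equation}\label{identity}
D:=\ell\nu^3-27m'n'=\ell\left(\phi_0^3+\frac{9h^2}r\phi_0^2-\frac{27}r\phi_1\phi_2+\frac{27h^3}{r^2}\phi\right).
\end{equation}

\begin{lemma}\label{complete}
With $\varphi$ denoting Euler's function, we have
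$$
|G(\xi)|\le\frac{3\,(\nu,k)}{|k|\,k^\sharp}\sum_{d\mid k,\ k^2\mid dD}\frac1{\varphi(d)}.
$$
If $j=1$ and $\nu m'n'=0$, then $G(\xi)=0$.
\end{lemma}

\begin{proof}
The function $g$ has period $q|k|$, and $\phi(z+qky)\equiv\phi(z)+qk\,y\cdot\nabla\phi(z)\pmod c$. Averaging over $y\in(\Z/k\Z)^3$, we may restrict the sum defining $G$ to the set $Z$ of those $z$ with $(mn,c)=1$ for which $k$ divides $\phi_0,\phi_1,\phi_2$.

Let $t$ run over the units modulo $c$ with $t\equiv1\pmod q$. The map $z\mapsto tz$ preserves $Z$, and it preserves $g$ by \eqref{g}, since $r$ is multiplied by $t^2$. It multiplies $\phi$ by $t$. The mean of $e(t\phi/c)$ over $t$ is a product of local factors. For $p^e\parallel k$ the factor has modulus $1$ if $p^{2e}\mid\phi$, modulus at most $1/(p-1)$ if $p^{2e-1}\parallel\phi$, and vanishes otherwise. So the mean is either zero or at most $1/\varphi(d)$ in modulus, for some $d\mid k$ with $k^2\mid d\phi(z)$. For $z\in Z$ this last condition implies $k^2\mid dD$, by \eqref{identity}.

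It remains to bound the density of $Z$, which we do modulo each $p^e\parallel k$. The congruences for $\phi_0$ and $\phi_1$ read
$$
\nu r\equiv3h^2,\qquad m'mr\equiv-h^3\pmod{p^e},
$$
and we may use $(h,r,m)$ as coordinates. Let $p^u=(\nu,p^e)$. If $u=e$, then $p^e\mid3h^2$, and the density is at most $(3,p)\,p^{-\lceil e/2\rceil}$. If $u<e$, then $v=v_p(h)$ is determined by $2v+v_p(3)=u$. Given $h$, the first congruence determines $r$ modulo $p^{e-u}$. If $3v<e$, the second one then determines $m$ modulo $p^{e-3v}$. The density is at most $p^{u-e-\max(v,\,e-2v)}$. In both cases it is at most $(3,p)\,p^{u-e-\lceil e/3\rceil}$, which proves the inequality.

Let $j=1$, and split the sum defining $G$ according to $(h,k)$. In each part there is a prime power $p^e\parallel k$ for which $v=v_p(h)$ is constant and $3v\le2e-2$. Put $i=v_p(c)-3v-1-v_p(3)$. Since $144\mid q$, we have $i\ge v_p(q)$ and $i\ge1+v_p(3)$. Choose a coordinate of $z$ whose dual variable is zero, and multiply its $p$-component by $1+p^iy$. This does not change $g$. As $3v+2i\ge v_p(c)$, it multiplies $e(\phi/c)$ by an additive character of $y$. This character is non-trivial, because $3v+i+v_p(3)<v_p(c)$. Averaging over $y$ gives $G(\xi)=0$.
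\end{proof}

\begin{lemma}\label{integral}
The integral $I(\xi)$ is negligible unless $D\ll Y^{13}\ell k^2R/X$. If $\nu\ne0$, then up to a negligible error
$$
I(\xi)\ll Y^2\,\frac{HMN}{R^{3/2}}\cdot\frac{|k|\,V}{K\,|\nu|}.
$$
If $j=2$ and $\nu m'n'=0$, then $I(\xi)$ is negligible.
\end{lemma}

\begin{proof}
Substitute $(h,m,n)=t\,(Hu,Mx,N)$, so that $t,x\asymp1$ and $u\ll1$. The Jacobian is $HMNt^2$, and
$$
\frac\phi c=\Lambda t\,f(u,x),\qquad f(u,x)=\frac\nu Vu+c_1x+c_2-\frac{u^3}x,\qquad\Lambda=\frac{H^3}{cR}=\frac Yq\cdot\frac{K^2}{k^2}\ge1,
$$
with real constants $c_1,c_2$. The derivatives of $f$ of order at least two are bounded. Each differentiation of $w$ costs $O(1)$ in $t$ or $x$, and $O(Y\Lambda^{1/2})$ in $u$, since $H/H_0\le\Lambda^{1/3}$.

Use a smooth partition of unity in $(u,x)$, subordinate to squares of side $\asymp\Lambda^{-1/2}$. Suppose that $|\nabla f|\ge Y^2\Lambda^{-1/2}$ somewhere on a square. After rescaling the square to unit size, one partial derivative of the phase is $\gg Y^2$ throughout, its higher derivatives are bounded, and each derivative of the amplitude costs $O(Y)$. The square is then negligible, by repeated integration by parts. On the other squares $f$ varies by $O(Y^2/\Lambda)$. If $|f|\ge Y^3/\Lambda$ somewhere on such a square, it is negligible by integration by parts in $t$. The remaining squares lie in the set
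$$
S=\{(u,x): u\ll1,\ x\asymp1,\ |\nabla f|\le Y^2\Lambda^{-1/2},\ |f|\le Y^3\Lambda^{-1}\}.
$$

On $S$ we have $\nu x/V-3u^2\ll Y^2\Lambda^{-1/2}\le Y^2|k|/K$. For given $u$ this confines $x$ to an interval of length $\ll Y^2|k|V/(K|\nu|)$, which gives the bound for $I(\xi)$.

If $S$ is not empty, evaluate \eqref{identity} at one of its points, with $t=1$. Put $\theta=Y^3\Lambda^{-1/2}$. Then $\phi_0\ll V\theta$, $\phi_1\ll HV\theta$ and $\phi\ll HV\min(\theta,\theta^2)$, whence also $\phi_2\ll HV\theta$. As $H^2=RV$, we get
$$
D\ll\ell V^3(\theta^2+\theta^3)\ll Y^9\ell V^3/\Lambda\le Y^{13}\ell k^2R/X.
$$

Finally, if $j=2$, then $|h^3/(cr)|\gg Y$ on the support of $w$. If $\nu$, $m'$ or $n'$ is zero, we integrate by parts with $h\partial_h$, $m\partial_m$ or $n\partial_n$ respectively. Each step gains a factor $Y$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
By the two lemmas, only the frequencies with $\nu m'n'\ne0$ matter in \eqref{dual}. Fix $k$, $\nu$ and $d\mid k$. The integer $D$ is a multiple of $k^2/d$ of size $O(Y^{13}\ell k^2R/X)$, so it takes $O(1+Y^{13}d\ell R/X)$ values. Each of them determines the non-zero integer $m'n'$, and thus leaves $O(Y)$ pairs $(m',n')$. Therefore
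$$
\sum_k\left(|\Sigma_k^1|+|\Sigma_k^2|\right)\ll Y^C\,\frac{HV}{KR^{1/2}}\left(\frac1\ell+\frac RX\right)\sum_{1\le k\le K}\frac1{k^\sharp}\sum_{1\le\nu\le X^C}\frac{(\nu,k)}\nu.
$$
The inner sum is $O(Y)$, and $\sum_{k\le K}1/k^\sharp\le\prod_{p\le K}(1+\frac3{p-1})\ll Y$. Moreover,
$$
\frac{HV}{KR^{1/2}}=Y^2\,\frac{BR^{1/2}}{A^3}=Y^2\Big(\frac RX\Big)^{1/2}.
$$
Combining this with \eqref{afterpoisson} and \eqref{flat} completes the proof. \qed

\section{Average of Dirichlet polynomials}\label{sec_poly}

For a sign $\varsigma=\pm1$, a weight $W$ and $N>0$, put
$$
P^\varsigma(N,W)=\sum_{(n,6)=1}\varsigma^{\Omega(n)}\mu^2(n)\rho_{a,b}(n)\,W(n/N).
$$
Thus $P^+$ models a piece of $1/L$, and $P^-$ a piece of $L$. Both vanish for $N\le\frac12$.

\begin{theo}\label{meansquare}
Fix signs $\varsigma_1,\dots,\varsigma_J$ with $\varsigma_1=+1$. If $N_1(N_2\cdots N_J)^2\le X^{1/2}$, then uniformly in the weights
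$$
\sum_{(a,b)\in\calF(X)}\ \prod_{i=1}^J\left|P^{\varsigma_i}(N_i,W_i)\right|^2\ll_{J,\epsilon}X^{5/6+\epsilon}.
$$
\end{theo}

To apply Proposition \ref{main} we have to replace a product of values of $\rho$ by a single value. The error comes from repeated prime factors, and it can be large at the primes dividing $\Delta$. We control it by an induction which gradually lowers the exponent, a device borrowed from \cite{HB2}.

\subsection{The induction}
Fix small $\eta,\delta>0$ and put
$$
\calS_{a,b}(Z)=\sup\Big\{\prod_{i=1}^JN_i^{-\eta}\left|P^{\varsigma_i}(N_i,W_i)\right| : N_1(N_2\cdots N_J)^2\le Z\Big\}.
$$
Call $\xi\ge0$ \emph{admissible} if $\sum_{\calF(X)}\calS_{a,b}(X^{1/2})^2\ll X^{5/6+\xi}$ for all $X\ge1$, uniformly in the weights. The bound $P^\varsigma(N,W)\ll N^{1/2+\epsilon}$ shows that $1$ is admissible. We shall prove that if $\xi$ is admissible, then so is $\max(C\delta,\,\xi-\delta\eta/2)$, with $C$ absolute. After finitely many steps $C\delta$ is admissible, and the theorem follows since $\delta$ and $\eta$ are arbitrary.

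The derivative of $N^{-\eta}P^\varsigma(N,W)$ with respect to $\log N$ is $N^{-\eta}P^\varsigma(N,W^*)$, where $W^*(x)=-\eta W(x)-xW'(x)$ is again a weight. We write each factor as the integral of its derivative and apply the Cauchy--Schwarz inequality. The region of integration has volume $O((\log2X)^J)$. It therefore suffices to prove, for fixed $N_i\ge\frac12$ as in the theorem, that
\begin{equation}\label{step}
(N_1\cdots N_J)^{-2\eta}\sum_{\Delta\ne0}\Psi\left(\frac aA,\frac bB\right)\prod_{i=1}^J\left|P^{\varsigma_i}(N_i,W_i)\right|^2\ll X^{5/6}\left(X^{C\delta}+X^{\xi-\delta\eta+\epsilon}\right).
\end{equation}

Put $N_{J+i}=N_i$, $\varsigma_{J+i}=\varsigma_i$ and $W_{J+i}=\overline{W_i}$. For a tuple $\bn=(n_1,\dots,n_{2J})$ of positive integers coprime with $6$, let $|\bn|=n_1\cdots n_{2J}$ and
$$
\alpha(\bn)=\prod_{i=1}^{2J}\mu^2(n_i)\rho(n_i),\qquad\beta(\bn)=\rho(|\bn|).
$$
The product in \eqref{step} equals $\sum_\bn\alpha(\bn)\prod_i\varsigma_i^{\Omega(n_i)}W_i(n_i/N_i)$. Both $\alpha$ and $\beta$ are multiplicative functions of $\bn$. Let $\gamma$ be the multiplicative function which equals $\alpha-\beta$ when $|\bn|>1$ is a prime power. Then
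$$
\alpha(\bn)=\sum_{\substack{\bc\,\bfm=\bn\\(|\bc|,|\bfm|)=1}}\gamma(\bc)\beta(\bfm)=\alpha'(\bn)+\alpha''(\bn),
$$
where $\alpha'$ collects the terms with $|\bc|\le X^\delta$, and $\alpha''$ the others.

\subsection{The contribution of \texorpdfstring{$\alpha'$}{alpha'}}
The number $\gamma(\bc)$ depends only on $(a,b)$ modulo $|\bc|$, and it is $O(|\bc|)$ by Lemma \ref{rho}. The pairs with $\Delta=0$ have the form $(-3u^2,2u^3)$, so there are $O(X^{1/6})$ of them in our range. By Lemma \ref{rho}(3) we may add them at a cost of $O(X^{2/3+C\delta})$.

Fix $\bc$ and the class of $(a,b)$ modulo $q=144|\bc|^2$. Fix also all the $m_i$ except $m_1$ and $m_{J+1}$, and let $\ell$ be their product. Then $\ell\ll U^2$, where $U=N_2\cdots N_J\gg1$. The two remaining variables carry no sign, since $\varsigma_1=+1$. Proposition \ref{main} applies to them, with $M=N_1/c_1$, $N=N_1/c_{J+1}$ and $R\ll N_1^2U^2\ll X$. The contribution of $\alpha'$ to \eqref{step} is thus
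$$
\ll X^{5/6+C\delta}\left(1+\frac{N_1^3U^5}{X^{3/2}}+\frac{N_1U^2}{X^{7/12}}\right)\ll X^{5/6+C\delta},
$$
because $N_1U^2\le X^{1/2}$.

\subsection{The contribution of \texorpdfstring{$\alpha''$}{alpha''}}
Here $\Delta\ne0$. Define $\kappa$ by the Dirichlet convolution $\alpha''=\kappa*\alpha$ in $2J$ variables. It is supported on the tuples $\be$ with $|\be|>X^\delta$.

Let $\alpha_p=\prod_i(1+\rho(p)z_i)$ and $\beta_p$ be the local generating series of $\alpha$ and $\beta$. Let $[f]$ denote the series obtained from $f$ by taking the absolute values of its coefficients. The part of $\kappa$ coming from a given $\bc$ is the convolution of the mass $\gamma(\bc)$ at $\bc$ with a multiplicative function. The local series of this function is $\alpha_p^{-1}$ if $p$ divides $|\bc|$, and $\beta_p\alpha_p^{-1}=1-(\alpha_p-\beta_p)\alpha_p^{-1}$ otherwise. Summing over $\bc$, we see that $|\kappa|$ is majorized by the multiplicative function with local series
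\begin{equation}\label{majorant}
1+2\,[\alpha_p-\beta_p]\,[\alpha_p^{-1}].
\end{equation}
By Lemma \ref{rho}(1), the sum of the coefficients of $[\alpha_p^{-1}]$ is bounded. If $p\nmid\Delta$, then $\beta_p=1+\rho(p)\sum z_i$, so the coefficients of \eqref{majorant} add up to $1+O(1/p)$. If $p\mid\Delta$, the coefficients of degree $j$ are $\ll(j+1)p^{\min(\lfloor j/6\rfloor,v)}$, by Lemma \ref{rho}(2).

Let $d(\be)$ be the largest $d$ such that $d^4\mid a$, $d^6\mid b$ and $d^6$ divides $|\be|$. Rankin's trick and the divisor bound for $\Delta$ give
\begin{equation}\label{mass}
\sum_{|\be|\ll X}\frac{|\kappa(\be)|}{d(\be)}\ll X^\epsilon\prod_p\left(1+O(p^{-1-\epsilon})\right)\prod_{p\mid\Delta}O_\epsilon(1)\ll X^{2\epsilon}.
\end{equation}

For a given pair $(a,b)$, the contribution of $\alpha''$ is at most $\sum_\be|\kappa(\be)|\prod_{i\le2J}|P^{\varsigma_i}(N_i/e_i,W_i)|$. One of the products $e_1\cdots e_J$ and $e_{J+1}\cdots e_{2J}$ is at least $d(\be)^3$. After multiplication by $(N_1\cdots N_J)^{-2\eta}$, and by \eqref{mass}, the contribution is
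\begin{equation}\label{large}
\ll X^{\epsilon-\delta\eta}\sum_{\substack{d^4\mid a,\ d^6\mid b\\(d,6)=1}}d\,\calS_{a,b}(X^{1/2})\,\calS_{a,b}(X^{1/2}d^{-3}).
\end{equation}

Let $(a,b)=(d^4a_1,d^6b_1)$. Then $\rho_{a,b}(p)=\rho_{a_1,b_1}(p)$ for $p\nmid d$, and $\rho_{a,b}(p)=0$ for $p\mid d$. The polynomials attached to $(a,b)$ are therefore obtained from those attached to $(a_1,b_1)$ by removing the Euler factors at $d$. Hence
$$
\calS_{a,b}(Z)\le\prod_{p\mid d}(1-2/\sqrt p)^{-J}\,\calS_{a_1,b_1}(Z)\ll X^\epsilon\calS_{a_1,b_1}(Z).
$$
On the support of $\Psi$ we have $(a,b)\in\calF(CX)$ and $(a_1,b_1)\in\calF(CXd^{-6})$. We sum \eqref{large} over $(a,b)$, apply the Cauchy--Schwarz inequality for each $d$, and use the admissibility of $\xi$ at the heights $CX$ and $CXd^{-6}$. The result is
$$
\ll X^{5/6+\xi-\delta\eta+\epsilon}\sum_{d\ge1}d\cdot d^{-5/2}.
$$
This proves \eqref{step}, and with it Theorem \ref{meansquare}. \qed

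\section{Average on the critical line}\label{sec_line}

\subsection{From \texorpdfstring{$1/L$}{1/L} to \texorpdfstring{$L$}{L}}

\begin{prop}\label{pieces}
For $N\le X^{1/2}$ we have, uniformly in the weight,
$$
\Avg_{E\in\calE(X)}\Big|\sum_n\frac{\mu_E(n)}{\sqrt n}W\Big(\frac nN\Big)\Big|^2\ll_\epsilon X^\epsilon,\qquad
\Avg_{E\in\calE(X)}\Big|\sum_n\frac{\lambda_E(n)}{\sqrt n}W\Big(\frac nN\Big)\Big|\ll_\epsilon X^\epsilon.
$$
\end{prop}

\begin{proof}
Put $\mathcal L=L(E,s+\frac12)$ and $S^\pm=\prod_{p\ge5}(1\pm\rho(p)p^{-s})$. Write $\mathcal L=Q^-S^-$ and $\mathcal L^{-1}=Q^+S^+$. By \eqref{local}, for $p\ge5$ the coefficient of $Q^\pm$ at $p$ is zero, and the one at $p^j$ is $\ll(j+1)^2(2/\sqrt p)^j$. For $p=2,3$ the coefficient at $p^j$ is at most $(j+1)p^{-j/2}$. So the coefficients of any fixed product of the $Q^\pm$ have a majorant which is independent of $E$ and whose sum up to $X$ is $O(X^\epsilon)$. The first bound now follows from Minkowski's inequality and Theorem \ref{meansquare} with $J=1$.

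For the second, let $z=X^\epsilon$ and fix $I$ with $z^I\ge2X^{1/2}$. Let $S_z^-$ be obtained by multiplying the $n$-th coefficient of $S^-$ by $\omega(n/z)$, and put $\mathcal L_z=Q^-S_z^-$. The series $\mathcal L\cdot(1-\mathcal L_z\mathcal L^{-1})^I$ is supported on $n>z^I$. Thus, for $n\le2N$, the coefficients of $\mathcal L$ are those of
$$
\sum_{j=1}^I(-1)^{j-1}\binom Ij\,(Q^-)^j(Q^+)^{j-1}\,(S_z^-)^j(S^+)^{j-1}.
$$
We fix the variables of the $Q^\pm$, decompose the others dyadically, and separate them in $W$ by Mellin inversion. This inserts factors $x^{i\tau}$ in the weights, which are harmless because the Mellin transform of $W$ decays rapidly. It remains to bound the mean of $\prod_{i\le J}|P^{\varsigma_i}(N_i,W_i)|$, where $J<2I$, $N_i\ge\frac12$, $\prod N_i\le2X^{1/2}$, and $N_i\le2z$ whenever $\varsigma_i=-1$.

Put $Z=\prod_i(2N_i)$, and let $i$ be the first index with $(2N_1)\cdots(2N_i)\ge Z^{1/2}$. The factors before the $i$-th one form a group, and so do those after it. Let $Z'\le Z''$ be the products of the numbers $2N_l$ over these two groups. Then
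$$
Z''^2\le Z,\qquad N_iZ'^2\le N_iZ'Z''\le Z.
$$
Join the $i$-th factor to the group of size $Z'$, and apply the Cauchy--Schwarz inequality to the two groups.

Since $P^+(\frac23,W)=W(\frac32)$ is a constant, Theorem \ref{meansquare} covers any product of total length at most $X^{1/4}$, whatever the signs. We use it with $X^{1+3\epsilon}$ in place of $X$. It then applies to the group of size $Z''$. It applies to the other group if $\varsigma_i=+1$, with $N_i$ as the distinguished length. It also applies if $\varsigma_i=-1$, because then $(N_iZ')^2\le2zZ$.
\end{proof}

\begin{theo}\label{lindelof}
For every $\epsilon>0$ there is $C=C(\epsilon)$ such that, for all real $t$,
$$
\Avg_{E\in\calE(X)}\left|L(E,\tfrac12+it)\right|\ll_\epsilon X^\epsilon(1+|t|)^C.
$$
\end{theo}

\begin{proof}
For $|t|>X^\epsilon$ this follows from the convexity bound. Otherwise we use the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}. It gives
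$$
|L(E,\tfrac12+it)|\le2\Big|\sum_n\frac{\lambda_E(n)}{n^{1/2+it}}V_t\Big(\frac n{\sqrt{N_E}}\Big)\Big|,\qquad V_t(y)=\frac1{2\pi i}\int_{\Re u=\epsilon}\frac{\Gamma(1+it+u)}{\Gamma(1+it)}\,\frac{e^{u^2}}{(2\pi y)^u}\,\frac{du}u,
$$
and $V_t(y)\ll_j(1+y/(1+|t|))^{-j}$. Decompose the sum dyadically. The pieces of length greater than $X^{1/2+2\epsilon}$ contribute $O(1)$. In the others we insert the integral defining $V_t$. The conductor then appears only through the factor $N_E^{u/2}\ll X^\epsilon$. We conclude by Proposition \ref{pieces}, applied at the height $X^{1+4\epsilon}$ to the weights $W_0(x)x^{-it-u}$.
\end{proof}

\subsection{Density of zeros}

\begin{lemma}\label{subharmonic}
Let $f$ be an entire function which is $O(|s|^2)$ on $\Re s\ge\frac12$. Suppose that for $\Re s>1$ it is given by an absolutely convergent Dirichlet series supported on $n>z$. Then for $\theta>0$, any integer $j\ge2$ and $\sigma=\Re s>\frac12$,
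$$
|f(s)|^\theta\le\frac{|s+1|^{j\theta}\,z^{-\theta(\sigma-1/2)}}{\pi(\sigma-\frac12)}\int_\R\frac{|f(\frac12+i\tau)|^\theta}{|\frac32+i\tau|^{j\theta}}\,d\tau.
$$
\end{lemma}

\begin{proof}
The function $|z^{s-1/2}f(s)(s+1)^{-j}|^\theta$ is bounded and subharmonic on $\Re s\ge\frac12$. It is therefore at most the Poisson integral of its boundary values. The Poisson kernel does not exceed $1/(\pi(\sigma-\frac12))$.
\end{proof}

\begin{theo}\label{density}
Let $\frac12<\sigma\le1$ and $T\ge1$. The proportion of $E\in\calE(X)$ for which $L(E,s)$ has a zero with $\Re s\ge\sigma$, $|\Im s|\le T$ is $\ll_{\sigma,\epsilon}X^{-(2\sigma-1)/6+\epsilon}\,T^{C(\epsilon)}$.
\end{theo}

\begin{proof}
We use a mollifier in the classical way. Let $z=X^{1/2}$, $P(s)=\sum\mu_E(n)\omega(n/z)n^{-s}$ and $f(s)=L(E,s)P(s)-1$. On the critical line, H\"older's inequality, Proposition \ref{pieces} and Theorem \ref{lindelof} give
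$$
\Avg|f(\tfrac12+i\tau)|^{2/3}\le1+\left(\Avg|L|\right)^{2/3}\left(\Avg|P|^2\right)^{1/3}\ll X^\epsilon(1+|\tau|)^C.
$$
Any zero of $L(E,s)$ has $\Re s\le1$, and $|f|=1$ there. Apply Lemma \ref{subharmonic} at such a zero, with $\theta=\frac23$ and $j$ large, and sum over $E$. The proportion in question is $\ll X^\epsilon T^Cz^{-\frac23(\sigma-\frac12)}$.
\end{proof}

\section{The distribution of \texorpdfstring{$L$}{L}-values}\label{sec_distribution}

Given the results of \S\ref{sec_line}, the arguments of this section follow the usual lines of the subject; compare \cite{JW}, \cite{Ko} and \cite{LZ}.

\subsection{The functions \texorpdfstring{$M_s$}{M} and \texorpdfstring{$\tilde M_s$}{M-tilde}}
Equip $T_p=\Z_p^2\setminus(p^4\Z_p\times p^6\Z_p)$ with the Haar measure normalized to have mass $1$. Almost every point of $T_p$ defines an elliptic curve over $\Q_p$, and hence a local factor $L_p(s)$. This factor is locally constant on $\Delta\ne0$; for $p=2,3$ this follows from Tate's algorithm. On the probability space $\prod_pT_p$, with expectation $\bbE$, put
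$$
\mathbf L(s)=\prod_pL_p(s),\qquad\Lg(s)=\sum_p\Lg_p(s),
$$
where $\Lg_p$ is $\log L_p$ or $L_p'/L_p$. With the quasi-characters $\psi_{z_1,z_2}(w)=\exp(\frac i2(z_1\bar w+z_2w))$ we define
$$
\tilde M_{s,p}(z_1,z_2)=\bbE\,\psi_{z_1,z_2}(\Lg_p(s)),\qquad\tilde M_s=\prod_p\tilde M_{s,p}.
$$
Let $|dw|$ be the Lebesgue measure on $\R$ if $s$ is real, and on $\C$ otherwise.

\begin{prop}\label{model}
Almost surely, $\mathbf L$ converges locally uniformly on $\Re s>\frac12$ to a function without zeros. For $\Re s>\frac12$, the function $\tilde M_s$ is entire in $z_1,z_2$ and equals $\bbE\,\psi_{z_1,z_2}(\Lg(s))$. The law of $\Lg(s)$ has a smooth density $M_s$ with respect to $|dw|$.
\end{prop}

\begin{proof}
Let $s=\sigma+it$. For $p\ge5$ we have
$$
\Lg_p(s)=c_p\left(\lambda(p)p^{-s}+O(p^{-2\sigma})\right),
$$
where $c_p$ is $1$ or $-\log p$. By \eqref{moments}, and since $\lambda(p)=0$ on the set removed from $\Z_p^2$, we have $\bbE\lambda(p)=0$ and $\bbE\lambda(p)^2\asymp1$. By Kolmogorov's theorem, the Dirichlet series $\sum\lambda(p)p^{-s}$ almost surely converges at all the points $\frac12+\frac1j$, $j\ge1$. This proves the first statement.

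Next, $\tilde M_{s,p}=1+O(p^{-2\sigma}\log^2p)$ locally uniformly in $z_1,z_2$, so the product converges to an entire function. Since $|\psi_{z_1,z_2}|^2$ is again a quasi-character, the partial products of the $\psi_{z_1,z_2}(\Lg_p(s))$ are bounded in $L^2$. We may thus pass to the limit under the expectation.

Let $z$ be large, and real if $s$ is real. Put $P=|z|^{1/\sigma+\epsilon}$ and $\xi_p=\Re(\bar z\Lg_p(s))$. By the prime number theorem, for a suitable $C=C(t)$ there are $\gg P/\log P$ primes $p\in[P,CP]$ with $|\Re(\bar zp^{-it})|\ge|z|/2$. For these primes $|\xi_p|\le1$, and the variance of $\xi_p$ is $\gg|z|^2P^{-2\sigma}$. Since $\cos x\le1-x^2/3$ on $[-2,2]$, we have $|\bbE e^{i\xi_p}|^2\le1-\frac23\operatorname{Var}\xi_p$. The other factors of $\tilde M_s(z,\bar z)$ have modulus at most $1$. Hence $|\tilde M_s(z,\bar z)|\le\exp(-|z|^\delta)$ for some $\delta>0$, and Fourier inversion gives the smooth density.
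\end{proof}

\subsection{Convergence in law}

\begin{lemma}\label{short}
Let $j\ge1$ and $\sigma_1>\frac12$. Let $|\beta_n|\le1$, with $\beta_n=0$ unless $(n,6)=1$ and $y<n\le z$, where $y\ge\frac12$ and $z^j\le X^{1/7}$. There is $\delta=\delta(\sigma_1)>0$ such that for $\Re s\ge\sigma_1$
$$
\Avg_{E\in\calE(X)}\Big|\sum_n\beta_n\lambda_E(n)n^{-s}\Big|^{2j}\ll_{j,\sigma_1}y^{-\delta}+X^{-\delta}.
$$
\end{lemma}

\begin{proof}
Extend the sum to all the pairs with $|a|\le A$, $|b|\le B$, and expand. The product $\lambda(n_1)\cdots\lambda(n_{2j})$ has period $r=n_1\cdots n_{2j}$ in $b$. By \eqref{moments}, its mean vanishes unless every prime factor of $r$ is repeated. There are $O(x^{1/2})$ such $r$ up to $x$, so the complete periods contribute $O(ABy^{-\delta})$. The incomplete ones contribute $\ll A\sum_{r\le z^{2j}}r^{1/2}\ll AX^{3/7}$.
\end{proof}

In what follows $L^\circ=L(E,\cdot)/(L_2L_3)$, and $S_z(s)=\sum_{n\le z,\,(n,6)=1}\lambda_E(n)n^{-s}$. Note that $|L^\circ|\asymp|L|$ on $\Re s\ge\frac12$.

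\begin{theo}\label{functional}
Let $E$ be uniformly distributed on $\calE(X)$. As $X\to\infty$, $L(E,\cdot)$ converges in law to $\mathbf L$ in the space of holomorphic functions on $\Re s>\frac12$, with the topology of locally uniform convergence.
\end{theo}

\begin{proof}
Fix a compact subset of the half-plane and let $\|\cdot\|$ be the supremum norm on it. Put $z=X^{1/8}$. Lemma \ref{short} with $\beta_n=(n/z)^\epsilon$ shows that $\Avg|S_z|\ll X^\epsilon$ on the critical line. Theorem \ref{lindelof} and Lemma \ref{subharmonic} with $\theta=1$ then give
$$
\Avg\|L^\circ-S_z\|\to0.
$$

Fix $y\ge3$. The part of $S_z$ supported on integers without prime factors greater than $y$ tends uniformly to $\prod_{5\le p\le y}L_p$. The rest is supported on $n>y$, and is controlled by Lemma \ref{short} and the mean value inequality. Thus
$$
\limsup_{X\to\infty}\ \Avg\Big\|L(E,\cdot)-\prod_{p\le y}L_p\Big\|\ll y^{-\delta}
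$$
for some $\delta>0$. An elementary sieve shows that $\calE(X)$ becomes equidistributed in $\prod_{p\le y}T_p$. So for fixed $y$ the finite product converges in law to the corresponding partial product of $\mathbf L$. These partial products tend almost surely to $\mathbf L$. Letting $y\to\infty$ proves the theorem.
\end{proof}

\subsection{Test functions of exponential growth}
Fix $s$ with $\Re s>\frac12$. Choose $\frac12<\sigma_0<\min(1,\Re s)$ and $T>1+|\Im s|$. Let $\calE^*(X)$ be the set of $E\in\calE(X)$ whose $L$-function has no zero in
$$
\calR=\{w:\Re w>\sigma_0,\ |\Im w|<T\}.
$$
For these curves $\Lg(E,\cdot)$ is defined on $\calR$ by analytic continuation. By Theorem \ref{density}, the omitted curves form a proportion $O(X^{-\delta})$ of $\calE(X)$.

\begin{theo}\label{distribution}
Let $\Phi$ be a continuous function with $\Phi(w)\ll e^{C|w|}$ for some $C$, or the characteristic function of a Borel set whose boundary is null for $|dw|$. Then
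$$
\lim_{X\to\infty}\Avg_{E\in\calE^*(X)}\Phi(\Lg(E,s))=\int M_s(w)\Phi(w)\,|dw|.
$$
In particular, the average of $\psi_{z_1,z_2}(\Lg(E,s))$ tends to $\tilde M_s(z_1,z_2)$ for all $z_1,z_2\in\C$.
\end{theo}

\begin{proof}
Consider the holomorphic functions which have no zero on the segment $[s,s+3]$ and have positive real part at $s+3$. They form an open set, on which the logarithm and the logarithmic derivative at $s$ are continuous. This set contains $\mathbf L$ almost surely, and it contains $L(E,\cdot)$ for $E\in\calE^*(X)$. By Theorem \ref{functional}, $\Lg(E,s)$ converges in law to $\Lg(s)$. It remains to show that $\exp(C|\Lg(E,s)|)$ has bounded mean on $\calE^*(X)$ for every $C$.

Choose open rectangles $\calR_4\Subset\dots\Subset\calR_0\Subset\calR$, such that $\calR_4$ contains $s$ and a closed disc $\mathcal D$ lying in $\Re w>3$. Write $\|\cdot\|_i$ for the supremum on $\calR_i$. After a conformal map, the Borel--Carath\'eodory theorem and the three circles theorem give, for holomorphic $f$ and a fixed $\theta\in(0,1)$,
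$$
\|f\|_{i+1}\ll\sup_{\mathcal D}|f|+\max\Big(0,\,\sup_{\calR_i}\Re f\Big),\qquad\|f\|_{i+1}\le\|f\|_i^{1-\theta}\,\sup_{\mathcal D}|f|^\theta.
$$
Let $E\in\calE^*(X)$. The convexity bound yields $\|\log L\|_1\ll\log X$, and then $\|\log L\|_2\ll(\log X)^{1-\theta}$. So $\|L^\circ\|_2\ll X^\epsilon$ for every $\epsilon>0$.

Given $j$, take $z=X^{1/(8j)}$. On $\mathcal D$ we have $L^\circ-S_z\ll z^{-1}$, whence
$$
\|L^\circ-S_z\|_3\ll\left(X^\epsilon+\|S_z\|_2\right)z^{-\theta}\ll1+\|S_z\|_2.
$$
By Lemma \ref{short} and the mean value inequality, $\|L\|_3^{2j}$ has bounded mean on $\calE^*(X)$. This holds for every $j$. Finally $\|\log L\|_4\ll\log(2+\|L\|_3)$, and Cauchy's formula gives the same bound for $(L'/L)(E,s)$. The required exponential moments are therefore bounded.
\end{proof}

\section{Open questions and remarks}\label{sec_questions}

\begin{question}
Is the mean of $|L(E,\frac12+it)|^2$ over $\calE(X)$ also $O(X^\epsilon)$?
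\end{question}

We have this exponent for the partial sums of $1/L$, but not for $L$. It would suffice to prove Theorem \ref{meansquare} under the weaker condition $N_1\cdots N_J\le X^{1/2}$. The case $J=2$, $N_1=N_2=X^{1/4}$ is already out of reach of Proposition \ref{main}.

\begin{question}
Can $\calE^*(X)$ be replaced by $\calE(X)$ in Theorem \ref{distribution}?
\end{question}

For bounded $\Phi$ it can, whatever value is assigned to $\Lg(E,s)$ on the omitted curves. For unbounded $\Phi$ a single zero very close to $s$ could spoil the average. Our results do not exclude such a zero for any individual curve.

\begin{question}
What happens for thinner families of elliptic curves, or for curves of higher genus?
\end{question}

The proof of Proposition \ref{main} averages over both $a$ and $b$. It also depends on the degree of the polynomial being three, since this is what makes the phase $h^3/mn$ homogeneous of degree one. We do not know a substitute for \eqref{identity} in these other settings.

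\end{document}
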